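\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\scl}{\operatorname{scl}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}

\title[The scl norm on random mapping classes]{The stable commutator length norm on the span of random mapping classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Run $d$ independent symmetric random walks for $n$ steps in a mapping class group, or in any group acting acylindrically on a hyperbolic space. We show that on the span of their endpoints, stable commutator length is asymptotic to $hn/(6\log n)$ times the $\ell^1$ norm, where $h$ is the entropy of the walk. This proves the cross-polytope conjecture of Calegari and Maher for these walks, in the optimal range $d=n^{o(1)}$.
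\end{abstract}

\maketitle

\section{Introduction}

Our main result determines the stable commutator length ($\scl$) of every linear combination of independent random elements. Throughout, $\mu$ is a finitely supported symmetric probability measure on a countable group $G$, and $w_n$ is the product of $n$ independent steps with law $\mu$. The entropy of the walk is
$$
h=\lim_{k\to\infty}\frac1k H(\mu^{*k}),\qquad H(p)=-\sum_x p(x)\log p(x).
$$

\begin{theorem}\label{main}
Suppose that $G$ acts acylindrically on a separable geodesic hyperbolic space, and that $\supp\mu$ generates a non-elementary subgroup. Let $d=d(n)$ satisfy $\log d=o(\log n)$, and let $g_1,\dots,g_d$ be independent copies of $w_n$. If $H_1(G;\Q)\ne0$, take $n$ even and condition each $g_i$ to lie in $[G,G]$. Then for every $\epsilon>0$ and all large $n$, with probability at least $1-\exp(-n^{1/4})$,
$$
(1-\epsilon)\frac{hn}{6\log n}\sum_i|t_i|\ \le\ \scl\Big(\sum_i t_ig_i\Big)\ \le\ (1+\epsilon)\frac{hn}{6\log n}\sum_i|t_i|
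$$
for all $(t_1,\dots,t_d)\in\R^d$.
\end{theorem}

\begin{remark}
The conclusion is false if $d$ grows like a positive power of $n$, and it is false without acylindricity. See Section \ref{final}.
\end{remark}

For a mapping class $f$, the number $\scl(f)$ is the limit of $\gamma_k/k$, where $\gamma_k$ is the least base genus of a surface bundle bounded by the mapping torus of $f^k$. The case $d=1$ gives a law of large numbers for this quantity.

\begin{theorem}\label{mcg}
Let $G$ be the mapping class group of a closed oriented surface of genus at least two, or $\operatorname{Out}(F_r)$ with $r\ge3$. Suppose that the subgroup generated by $\supp\mu$ is not virtually cyclic and contains a pseudo-Anosov, respectively fully irreducible, element. Then almost surely
$$
\lim_{n\to\infty}\frac{\log n}{n}\,\scl(w_n)=\frac h6 .
$$
\end{theorem}

The upper bound needs no geometry. We prove the following in Section 3.

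\begin{theorem}\label{upper}
Let $G$ be any countable group and let $h'>h$. For large $n$, outside an event of probability $\exp(-n^{1/3})$, either $w_n$ is nonzero in $H_1(G;\Q)$ or $\scl(w_n)\le h'n/(6\log n)$.
\end{theorem}

We follow the scheme by which Kahn and Markovic \cite{KM} built surfaces in hyperbolic 3-manifolds. Instead of searching for one surface, we put a product weight on all tripods with long legs. By equidistribution, the total weight of the third leg does not depend on the first two. A symmetry then lets us pair the free ends exactly. In our case the legs are stretches of the walk with slightly fewer than $(\log n)/2h$ steps, and the symmetry is inversion.

The lower bound comes from the next theorem.

\begin{theorem}\label{lower}
Let $G$, $\mu$ and $d$ be as in Theorem \ref{main}, and let $g_1,\dots,g_d$ be independent copies of $w_n$, with no conditioning. For every $\epsilon>0$ and all large $n$, the following holds with probability at least $1-\exp(-n^{1/2})$. Whenever a product of $K$ of the elements $g_i$, repetitions allowed, is a product of $\gamma\ge1$ commutators,
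$$
\gamma\ge(1-\epsilon)\,K\,\frac{hn}{6\log n}.
$$
\end{theorem}

In Section 2 we show that a surface with piecewise geodesic boundary in any hyperbolic space, proper or not, has a triangulation whose edges pair off most of the boundary into fellow-travelling segments. In Section 4 we use acylindricity to turn such pairs into relations between increments of the walks. We then use entropy to bound the average length of a pair.

The closest earlier work is that of Calegari and Walker \cite{CW}. They proved the analogue of Theorem \ref{main} for a fixed number of random reduced words in a free group. The use of tripods for $\scl$ is due to them, and so is the idea of reaching the constant $1/6$ by counting combs. Their lower bound rests on the description of surfaces in free groups by fatgraphs. Calegari and Maher \cite{CM} showed that $\scl(w_n)$ has order $n/\log n$ in hyperbolic, relatively hyperbolic and mapping class groups. They conjectured that the unit ball of a random subspace is close to a cross-polytope, which they record as known only for free groups. They also proved Theorem \ref{upper} for simple random walks, with the entropy of the free group on the same generators in place of $h$. The method of Section 2 goes back to Olshanskii \cite{O1,O2}. We treat only random walks, and make no claim about elements chosen uniformly from a sphere.

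\section{Surfaces with piecewise geodesic boundary}

\subsection{Boundary maps and triangulations}
Let $X$ be a geodesic space whose triangles are $\delta$-thin, with $\delta\ge1$. This means that the map from a triangle to its comparison tripod identifies only points at distance at most $\delta$. We write $(x|y)_z$ for the Gromov product. Constants in this section depend only on $\delta$.

Let $S$ be a compact oriented surface of genus $\gamma\ge1$ with one boundary component, divided into $V$ arcs called \emph{sides}. A \emph{boundary map} is an isometric action of $\pi_1(S)$ on $X$, together with a continuous equivariant map to $X$ from the boundary of the universal cover of $S$. We require each lift of a side to go homeomorphically onto a geodesic segment, or to a point. Lengths on $\partial S$ are measured in $X$.

Shrinking each side to a point gives a surface with $V$ marked points on its boundary. By a \emph{triangulation} we mean one whose vertices are these points. Every system of disjoint, essential, pairwise non-isotopic arcs between marked points extends to a triangulation. By Euler's formula a triangulation has
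\begin{equation}\label{edges}
E=6\gamma-3+2V
\end{equation}
edges, of which $V$ lie in the boundary. Each end of an edge determines a side.

\begin{theorem}\label{bands}
There is a constant $C_0$ with the following property. For every boundary map there are a triangulation, numbers $\ell(e)\ge0$ for its edges, and for each end of $e$ an interval of length $\ell(e)$ in the corresponding side, such that
\begin{enumerate}
\item the intervals of distinct ends have disjoint interiors;
\item the length of $\partial S$ is at most $2\sum_e\ell(e)+C_0E$;
\item if $\ell(e)>0$ and $e$ is lifted to the universal cover, then the images of its two intervals stay within $C_0$ of each other when traversed at unit speed, one along and one against the boundary orientation.
\end{enumerate}
\end{theorem}

\subsection{Bands in a polygon}
A \emph{band} is an embedded rectangle that meets the boundary exactly in two opposite edges, its \emph{banks}, each contained in a side. The other two edges are its \emph{rungs}. We require the endpoints of a lift of a rung to be within $5\delta$ of each other in $X$. The same definition applies to a disc whose boundary is mapped to a geodesic polygon.

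\begin{lemma}\label{polygon}
Let $P$ be a disc whose boundary is mapped to a geodesic $p$-gon in $X$. Then $P$ contains at most $2p$ disjoint bands, each with banks of equal length, whose banks cover all but $11\delta p$ of the perimeter.
\end{lemma}

\begin{proof}
We may ignore sides of length zero. Let $z_0,\dots,z_p=z_0$ be the vertices. We define a height function on $\partial P$. Along the side $[z_i,z_{i+1}]$ it falls at unit speed from $\dist(z_0,z_i)$ to $(z_i|z_{i+1})_{z_0}$, and then rises at unit speed to $\dist(z_0,z_{i+1})$. On the falling part, a point of height $r$ is within $\delta$ of the point of $[z_0,z_i]$ at distance $r$ from $z_0$. The same holds on the rising part with $[z_0,z_{i+1}]$.

Cut $\partial P$ open at $z_0$. Identify two points if they have the same height and the height is at least that large between them. The quotient is a finite rooted tree. Take as its vertices the images of the $z_i$ and of the turning points. It has at most $2p$ edges. Each edge is covered by two segments of $\partial P$, each within a falling or a rising part, and these pairs are unlinked.

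Let an edge $e$ run from height $a$ to height $b>a$. Let $w^-(e)$ and $w^+(e)$ be the distances in $X$ between its two points of height $a$, and of height $b$, respectively. By the triangle inequality, $w^+(e)$ is at most the sum of $w^-(e')$ over the children $e'$ of $e$. Hence
\begin{equation}\label{telescope}
\sum_e\big(w^+(e)-w^-(e)\big)\le0 .
\end{equation}
The two segments over $e$ follow geodesics from $z_0$. By thinness, their points of height $r\in[a,b]$ are at distance at most
\begin{equation}\label{width}
\max\{w^+(e)-2(b-r),\,0\}+5\delta .
\end{equation}
So the heights between $a$ and $b-w^+(e)/2$, if there are any, give a band. The part of the two segments left uncovered has total length $\min\{2(b-a),w^+(e)\}$. By (\ref{width}) with $r=a$, this is at most $w^+(e)-w^-(e)+5\delta$. By (\ref{telescope}) the total uncovered length is at most $10\delta p$. Shrinking the bands slightly makes them disjoint.
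\end{proof}

\subsection{Bands in a surface}

\begin{lemma}\label{surface}
For every boundary map, $S$ contains at most $C(V+\gamma)$ disjoint bands whose banks cover all but $C(V+\gamma)$ of the length of $\partial S$.
\end{lemma}

\begin{proof}
A \emph{cut graph} is a finite graph $\Theta\subset S$ that contains $\partial S$ and whose complement is an open disc, with an equivariant extension of the boundary map that is geodesic on edges. Its \emph{cost} is the total length of the interior edges. Choose $\Theta$ with cost within $1$ of the infimum.

Pruning interior vertices of valence one, and straightening at those of valence two, does not raise the cost. So we may assume that all interior vertices have valence at least three. Since $\chi(\Theta)=-2\gamma$, there are at most $6\gamma$ interior edges, and they meet $\partial S$ in at most $4\gamma$ points. Cutting along $\Theta$ gives a polygon $P$ with at most $V+16\gamma$ sides. Apply Lemma \ref{polygon} to $P$.

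Suppose that one of the bands has a bank $I$ in $\partial S$ and a bank $I'$ in an interior edge, of length more than $10\delta+1$. After shrinking it slightly, we may assume that $I'$ contains no vertex. Add the two rungs to $\Theta$ and map them to geodesics. They cut $P$ into the band and two other discs. The second copy of $I'$ in $\partial P$ is disjoint from $I$ and $I'$, so it borders one of these two discs. Delete the interior of $I'$. The complement of the graph now consists of two discs. Deleting an interior edge that lies between them gives a cut graph, and the cost has dropped by more than $1$. This contradicts the choice of $\Theta$.

Thus bands with exactly one bank in $\partial S$ are short. The bands with both banks in $\partial S$ are the ones we want.
\end{proof}

\subsection{Proof of Theorem \ref{bands}}
Take the bands from Lemma \ref{surface}. Each gives an arc between marked points. If the arc is inessential, both banks lie in one lift of a side. The endpoints of the outer rung are then joined by a geodesic that contains both banks, so the banks have total length at most $5\delta$. We discard these bands.

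The remaining bands in one isotopy class are parallel. Together with the rectangles between them they form a single band, whose rungs are the two outermost rungs. An essential band that meets one of these rectangles belongs to the same class, so the merged bands are disjoint.

The two banks of a merged band have lengths that differ by at most $10\delta$. Trim the longer one and let $\ell(e)$ be the common length. Two geodesics of equal length with close endpoints fellow-travel. Since $S$ is oriented, the banks run in opposite directions. This gives (3). Extend the arcs to a triangulation, and set $\ell(e)=0$ on the edges that carry no band. Then (1) is clear, and (2) follows from $V+\gamma\le E$. \qed

\section{Gluing tripods}

\subsection{Quasimorphisms}
A homogeneous quasimorphism is a function $\phi\colon G\to\R$ such that $\phi(g^k)=k\phi(g)$ for all integers $k$, and whose defect $D(\phi)=\sup|\phi(gg')-\phi(g)-\phi(g')|$ is finite. It is constant on conjugacy classes.

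If a power of $g$ lies in $[G,G]$, then $\scl(g)$ is the limit of $\cl(g^k)/k$ over such powers, where $\cl$ is the least number of commutators needed. This extends to a seminorm on real chains $c=\sum t_ig_i$ that vanish in $H_1(G;\R)$. Bavard duality (\cite{Bav}, and \cite[Section 2.6]{Cal} for chains) states that
\begin{equation}\label{bavard}
\scl(c)=\tfrac12\sup\Big\{\sum t_i\phi(g_i):\ D(\phi)\le1\Big\}.
\end{equation}
In the rest of this section $\phi$ is homogeneous with $D(\phi)\le1$.

Let $Y$ be a compact oriented surface whose components have negative Euler characteristic. Suppose that it maps to a classifying space of $G$, with boundary classes $c_j$. Cutting $Y$ into pairs of pants shows that
\begin{equation}\label{pants}
\Big|\sum_j\phi(c_j)\Big|\le-\chi(Y).
\end{equation}

\subsection{Balanced collections of words}
Consider a finite collection of cyclic words whose letters are labelled by elements of $G$. A \emph{corner} is a letter together with its successor, and its \emph{type} is the pair of their labels. The value of $\phi$ on a word is its value on the product of the labels. Let $p$ be a finitely supported symmetric probability measure on $G$.

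\begin{definition}
A collection with $T$ letters is \emph{balanced} if it has exactly $Tp(x)p(y)$ corners of type $(x,y)$, for all $x,y\in G$.
\end{definition}

\begin{proposition}\label{exact}
The sum of $\phi$ over the words of a balanced collection is at most $T/6$ in absolute value.
\end{proposition}

\begin{proof}
There are $Tp(x)$ letters with label $x$, so $p$ is rational. A \emph{tripod} is an ordered triple of corners $(c_0,c_1,c_2)$, where $c_i$ has type $(x_i^{-1},x_{i+1})$ and indices are taken modulo $3$. We think of it as a vertex with three cyclically ordered legs. Leg $i$ has type $(a,b)$, where $a$ is the first letter of $c_i$ and $b$ is the second letter of $c_{i-1}$. These letters have labels $x_i^{-1}$ and $x_i$. Take
$$
\frac{Z}{p(x_0)p(x_1)p(x_2)}
$$
copies of each tripod, where $Z$ is chosen to make all these numbers even integers.

Fix letters $a$ and $b$ with labels $x^{-1}$ and $x$. If leg $0$ has type $(a,b)$, then $c_0$ and $c_2$ are determined, and so are $x_1$ and $x_2$. There are $Tp(x_1)p(x_2)$ choices for the third corner. So $ZT/p(x)$ copies have leg $0$ of type $(a,b)$, and by cyclic symmetry there are $3ZT/p(x)$ legs of this type in all. This number is even, and it does not change when $a$ and $b$ are exchanged.

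We can therefore pair the legs of type $(a,b)$ with those of type $(b,a)$. Label the resulting edge, oriented away from the leg of type $(a,b)$, by the label of $b$. We obtain a trivalent ribbon graph labelled by $G$. Let $Y$ be its thickening.

Along $\partial Y$ every letter is followed by its successor, so each boundary component reads a positive power of one of our words. A letter $b$ with label $x$ has $Tp(x)$ partners $a$, so it is read $3ZT^2$ times. The graph has $3ZT^3$ legs and $ZT^3$ vertices, whence $-\chi(Y)=ZT^3/2$. Now divide (\ref{pants}) by $3ZT^2$.
\end{proof}

\subsection{Correcting the imbalance}

\begin{proposition}\label{approx}
Let $y_1,\dots,y_N\in G$, and let $\pi$ be the empirical distribution of the pairs $(y_i,y_{i+1})$, with indices modulo $N$. Put $\theta=\|\pi-p\otimes p\|_1$. Then
$$
\Big|\phi(y_1\cdots y_N)-\sum_i\phi(y_i)\Big|\le\Big(\frac16+3\theta\Big)N .
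$$
\end{proposition}

\begin{proof}
By continuity we may assume that $p$ is rational. Take enough copies of the cyclic word $y_1\cdots y_N$ that the total number $T$ of letters makes every $Tp(x)p(y)$ an integer.

For a collection of cyclic and linear words, let $\Delta$ be the sum of $\phi$ over the words minus the sum of $\phi$ over the letters. Cutting or creating a corner changes $\Delta$ by at most $1$. Adding or removing an isolated letter does not change it.

At most $\theta T/2$ letters are in excess of the counts $Tp(x)$. Cut the corners on both sides of them and remove them. Cut at most $\theta T/2$ further corners, so that no type $(x,y)$ occurs more than $Tp(x)p(y)$ times. Then add isolated letters until each label $x$ occurs $Tp(x)$ times.

The number of letters with label $x$ that lack a successor now equals the number of missing corners of the types $(x,\cdot)$. The same is true for predecessors. So we can create the missing corners and obtain a balanced collection. We have cut at most $3\theta T/2$ corners and created equally many.

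In a balanced collection the sum of $\phi$ over the letters is zero, because $p$ is symmetric. By Proposition \ref{exact} we end with $|\Delta|\le T/6$. Hence we began with $|\Delta|\le T/6+3\theta T$.
\end{proof}

\subsection{Proof of Theorem \ref{upper}}
Choose $h<h_1<h_2<h'$. Put $\ell=\lfloor(\log n)/2h_2\rfloor$, $N=\lfloor n/\ell\rfloor$ and $p=\mu^{*\ell}$. Write $w_n=y_1\cdots y_Nz$, where the $y_i$ are independent with law $p$ and $z$ has fewer than $\ell$ steps.

Let $F=\{y:p(y)\ge e^{-h_1\ell}\}$, so that $|F|^2\le n^{h_1/h_2}$. Fix $k$ with $H(\mu^{*k})<kh_1$. The number $-\log p(w_\ell)$ is at most a constant plus the sum of $-\log\mu^{*k}$ over consecutive stretches of $k$ steps. By Hoeffding's inequality, $p(G\setminus F)$ is exponentially small in $\ell$.

Each pair $(y_i,y_{i+1})$ is independent of all the others except its two neighbours. So $\pi(x,y)$ has variance at most $3p(x)p(y)/N$. By the Cauchy--Schwarz inequality,
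$$
\mathbb E\,\theta\le\sqrt{3|F|^2/N}+4p(G\setminus F)\le n^{-c}
$$
for some $0<c<1/4$ and all large $n$. Changing one $y_i$ changes $\theta$ by at most $4/N$. The bounded differences inequality \cite{McD} gives
$$
\Prob(\theta>2n^{-c})\le\exp(-Nn^{-2c}/8)\le\exp(-n^{1/3}).
$$

Suppose that $\theta\le2n^{-c}$ and that $w_n$ vanishes in $H_1(G;\Q)$. Choose a subset of $\supp\mu$ that gives a basis for the span of $\supp\mu$ in $H_1(G;\Q)$. Subtracting a homomorphism from $\phi$, we may assume that $\phi$ vanishes on this subset. This changes neither $\phi(w_n)$ nor $D(\phi)$.

Each element of $\supp\mu$ differs from a combination of the basis by a null-homologous chain. So (\ref{bavard}) bounds $|\phi|$ on $\supp\mu$, independently of $\phi$. It follows that $|\phi(y_i)|$ and $|\phi(z)|$ are at most $C\ell$. Since $\sum_yp(y)\phi(y)=0$, we get $|\sum_i\phi(y_i)|\le C\ell\theta N$. Proposition \ref{approx} now gives
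$$
\phi(w_n)\le\Big(\frac16+3\theta+C\ell\theta\Big)N+C\ell+1=(1+o(1))\frac{h_2n}{3\log n},
$$
uniformly in $\phi$. The theorem follows from (\ref{bavard}). \qed

\section{Bands and the random walk}

We begin with an outline of the proof of Theorem \ref{lower}. Cut the walks into blocks whose length is a large multiple of $m=(\log n)/h$, and let these blocks be the sides of the surface. Each edge from Theorem \ref{bands} says that a stretch of one block nearly determines a stretch of another.

Now go around a vertex of the triangulation. Each new neighbour is one of about $e^{hm}$ blocks, and it has to satisfy the constraints of two new edges. So two edges can account for at most about $m$ steps on average. This gives at least $Kn/m$ edges, and by (\ref{edges}) the genus is about one sixth of the number of edges.

\subsection{Preliminary facts}
Let $X$ be the space on which $G$ acts and fix $o\in X$. Rescale $X$ so that each element of $\supp\mu$ moves $o$ by at most $1$. Acylindricity means that for every $r$ there are $\alpha(r)$ and $\beta(r)$ such that at most $\beta(r)$ elements of $G$ move each of two given points by at most $r$, provided that the points are at least $\alpha(r)$ apart. A subgroup is non-elementary if it contains two independent loxodromic elements.

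We use the following results.
\begin{enumerate}
\item Almost surely $-\frac1k\log\mu^{*k}(w_k)\to h$. Moreover $h>0$, since $\supp\mu$ generates a non-amenable group \cite{Der,KV}.
\item Almost surely $w_ko$ converges to a point of $\partial X$, and the law of this point has no atoms. Also $\frac1k\dist(o,w_ko)$ converges almost surely to a constant $\lambda>0$ \cite[Theorems 1.1 and 1.2]{MT}.
\end{enumerate}

\begin{lemma}\label{shadow}
For every $\rho>0$ there is $R_0$ such that for all $y\in X$,
$$
\Prob\Big(\sup_j\,(y|w_jo)_o>R_0\Big)\le\rho .
$$
\end{lemma}

\begin{proof}
Let $w'_j$ be an independent copy of the walk. The square of the probability in question is at most the probability that $\sup_{i,j}(w_io|w'_jo)_o>R_0-\delta$. This supremum is almost surely finite, since the two walks converge to different boundary points.
\end{proof}

\subsection{Regular blocks}
Fix a large integer $M$ and set
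$$
L=M^2,\qquad s=\Big\lceil\frac{\log(dn)}{hM}\Big\rceil,\qquad b=Ls,\qquad N=\Big\lfloor\frac nb\Big\rfloor,\qquad\Lambda=e^{hs}.
$$
Thus $\Lambda^M\ge dn$. The constants $C,C_1,C_2$ below do not depend on $M$ or $n$. We always assume that $n$ is large in terms of $M$.

Divide the steps of each $g_i$ into $N$ \emph{blocks} of $b$ steps and a \emph{remainder}. Divide each block into $L$ \emph{cells} of $s$ steps. A \emph{run} $J$ is a set of consecutive cells in one block. We write $|J|$ for the number of its cells and $x_J$ for the product of its steps. The run is \emph{typical} if
$$
\mu^{*|J|s}(x_J)\le\Lambda^{1-|J|}.
$$

Consider one block, with partial products $w_0,\dots,w_b$. Choose a geodesic $\sigma\colon[0,|\sigma|]\to X$ from $o$ to $w_bo$. The \emph{range} of the cell between times $js$ and $(j+1)s$ is the interval $[j\lambda s,(j+1)\lambda s]$. For an integer $\tau\ge0$, let $t(\tau)$ be the first time $t$ at which $\dist(o,w_to)\ge\tau$.

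Given integers $R,R_1,k_0$, we call $\tau$ \emph{good} if $R_1\le\tau\le|\sigma|-R_1$ and
\begin{itemize}
\item $\dist(w_{t(\upsilon)}o,\sigma(\upsilon))\le R$ for $\upsilon=\tau-R_1,\ \tau,\ \tau+R_1$;
\item $t(\tau+R_1)-t(\tau-R_1)\le k_0$.
\end{itemize}

\begin{definition}
A block is \emph{regular} if all its runs are typical, if $|\dist(o,w_to)-\lambda t|<\lambda s$ for all $t\le b$, and if fewer than $\lambda s/4$ integers in $[0,|\sigma|]$ fail to be good.
\end{definition}

\begin{lemma}\label{regular}
There are $R,R_1,k_0$, independent of $n$, such that
$$
R_1\ge2R+\alpha(4R+2C_0+2)
$$
and a block is regular with probability at least $1-1/M$.
\end{lemma}

\begin{proof}
The first two conditions hold with probability tending to $1$, by the results quoted above. Let $\rho=\lambda/(100LM)$, and take $R_0$ from Lemma \ref{shadow}. Continue the walk for all time. Since $t(\tau)$ is a stopping time, with probability at least $1-\rho$ we have
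\begin{equation}\label{forward}
(o|w_jo)_{w_{t(\tau)}o}\le R_0\quad\text{for all }j\ge t(\tau).
\end{equation}

If (\ref{forward}) holds and $\tau\le|\sigma|$, then $t(\tau)\le b$, and $w_{t(\tau)}o$ is within $R_0+\delta$ of $\sigma$. Its distance from $o$ lies in $[\tau,\tau+1)$. So it is within $R=\lceil2R_0+2\delta+1\rceil$ of $\sigma(\tau)$. Now choose $R_1$ as in the statement.

The inequality (\ref{forward}) also gives
$$
\dist(o,w_jo)\ge\tau+\dist(w_{t(\tau)}o,w_jo)-2R_0 .
$$
Choose $k_0$ with $\Prob(\dist(o,w_{k_0}o)<2R_1+2R_0)\le\rho$. Then for each $\tau$, the probability that $\tau$ lies in $[R_1,|\sigma|-R_1]$ and is not good is at most $4\rho$.

Since $|\sigma|\le b$, the expected number of integers in $[0,|\sigma|]$ that are not good is at most $4\rho(b+1)+2R_1+2$. By Markov's inequality, the third condition fails with probability at most $16\rho L/\lambda+o(1)$, which is less than $1/(2M)$.
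\end{proof}

\subsection{Opposite runs}
The space $X$ need not be proper, so fellow-travelling in $X$ does not directly constrain the steps of the walk. The next lemma supplies the constraint. It is the only place where we use acylindricity.

\begin{lemma}\label{opposite}
There is a deterministic symmetric set $\Psi\subset G$, with $|\Psi|\le\Lambda^{C_1}$, for which the following holds. Let $\sigma,\sigma'$ be the geodesics of regular blocks, and suppose that for some $g\in G$,
$$
\dist\big(\sigma(a+r),\,g\sigma'(a'-r)\big)\le C_0\qquad(0\le r\le\ell).
$$
Suppose that $q=\lfloor\ell/\lambda s\rfloor-1$ is positive. Then the blocks contain runs $I$ and $I'$ of $q$ cells, with ranges in $[a,a+\ell]$ and $[a'-\ell,a']$ respectively, such that when their cells are paired in reverse order, every run $J\subset I$ and its partner $J'\subset I'$ satisfy
\begin{equation}\label{opp}
x_J\in\Psi\,x_{J'}^{-1}\,\Psi .
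\end{equation}
\end{lemma}

\begin{proof}
Let $B(r)$ be the set of products of at most $r$ elements of $\supp\mu$. Put $r_0=2R+C_0+1$. Let $\Phi$ be the set of $u\in G$ for which there are $x,y\in B(k_0)$ with
$$
\dist(o,yo)\ge R_1-2R,\qquad\dist(o,uo)\le r_0,\qquad\dist(xo,uyo)\le r_0 .
$$
If $u$ and $u'$ both work for the pair $(x,y)$, then $u^{-1}u'$ moves $o$ and $yo$ by at most $2r_0$. By the choice of $R_1$, the set $\Phi$ is finite, and it does not depend on $n$. Let
$$
\Psi=B(4s)\,(\Phi\cup\Phi^{-1})\,B(4s).
$$
For large $n$ we have $|\Psi|\le\Lambda^{C_1}$, where $C_1$ depends only on $\mu$.

Let $I$ consist of the first $q$ cells with range in $[a,a+\ell]$, and $I'$ of the last $q$ cells with range in $[a'-\ell,a']$. Let $js$ be an endpoint of a cell of $I$, and let $j's$ be the corresponding time for $I'$. Then $j\lambda s+j'\lambda s$ differs from $a+a'$ by less than $\lambda s$.

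We use primes for the second block. Take a cell of $I$ with endpoint $js$. By regularity, its range contains an integer $\tau\le a+\ell-R_1$ such that both $\tau$ and $\tau'=\lfloor a+a'-\tau\rfloor$ are good in their blocks. Then
$$
u=w_{t(\tau)}^{-1}\,g\,w'_{t'(\tau')}
$$
belongs to $\Phi$, as we see by taking
$$
x=w_{t(\tau)}^{-1}w_{t(\tau+R_1)},\qquad y=(w'_{t'(\tau')})^{-1}w'_{t'(\tau'-R_1)}.
$$
The second condition of regularity gives $|t(\tau)-js|\le4s$ and $|t'(\tau')-j's|\le4s$. Hence $\psi_j=w_{js}^{-1}gw'_{j's}$ belongs to $\Psi$. If $J$ runs from time $is$ to time $js$, then $x_J=\psi_i\,x_{J'}^{-1}\,\psi_j^{-1}$.
\end{proof}

We call runs that satisfy (\ref{opp}) \emph{opposite}. This relation is symmetric. Put $C_2=\lceil2C_1+1\rceil$. For a fixed run $J$ and a fixed $y\in G$,
\begin{equation}\label{match}
\Prob\big(J\text{ is typical and }x_J\in\Psi y^{-1}\Psi\big)\le|\Psi|^2\Lambda^{1-|J|}\le\Lambda^{C_2-|J|}.
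\end{equation}

\subsection{Combs}
Let $A=M+3C_2+1$.

\begin{definition}
For $1\le k\le L$, a \emph{comb with $k$ teeth} is a sequence of distinct blocks $\beta_0,\dots,\beta_k$, together with at most three disjoint typical runs in each $\beta_i$ with $i\ge1$. Each of these runs must be opposite to a run in an earlier block of the sequence, and together they must contain at least $kA$ cells.

A \emph{comb with no teeth} is a block that contains two disjoint, typical, opposite runs, each with more than $C_2$ cells.
\end{definition}

The blocks of a comb may come from different walks.

\begin{lemma}\label{exceptional}
With probability at least $1-\exp(-n^{1/2})$ there is a set $U$ of blocks and remainders such that
\begin{enumerate}
\item each walk has at most $4N/M$ members in $U$;
\item $U$ contains all remainders and all blocks that are not regular;
\item every comb has a block in $U$.
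\end{enumerate}
\end{lemma}

\begin{proof}
Specify the positions of all blocks and runs in a comb with $k\ge1$ teeth, including the runs to which its runs are opposite. Reveal the blocks in order. Disjoint runs are independent, so by (\ref{match}) these positions give a comb with probability at most
$$
\Lambda^{3kC_2-kA}=\Lambda^{-k(M+1)}.
$$
The number of possible positions is at most $C(M)\,dN\,(dn)^k\le C(M)\,dN\,\Lambda^{kM}$. Specified positions give a comb with no teeth with probability at most $\Lambda^{-1}$. Hence the expected number $\kappa$ of combs satisfies
$$
\kappa\le C(M)\,dN/\Lambda=o(N),
$$
because $\Lambda\ge n^{1/M}$ and $d=n^{o(1)}$.

Combs with no common block occur independently. So the probability that there are $j$ combs with pairwise disjoint sets of blocks is at most $\kappa^j/j!$. For $j=\lceil N/(M(L+1))\rceil$ this is at most $e^{-j}$. If there are no such $j$ combs, a maximal disjoint family of combs uses at most $N/M$ blocks.

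By Lemma \ref{regular} and Hoeffding's inequality, each walk has at most $2N/M$ irregular blocks, except with total probability $d\exp(-2N/M^2)$. Let $U$ consist of the blocks of the maximal family, the irregular blocks and the remainders. Since $N$ has order $n/\log n$, the lemma follows.
\end{proof}

\subsection{The fan inequality}
Assume that $U$ exists. From here on the argument is deterministic.

Suppose that a product of $K$ of the $g_i$ is a product of $\gamma\ge1$ commutators. This gives a homomorphism $\pi_1(S)\to G$, where $S$ has genus $\gamma$ and one boundary component. Divide $\partial S$ into $V=K(N+1)$ sides, labelled by the successive blocks and remainders of the $K$ factors. Map each lift of a side to the appropriate translate of the geodesic of its label. For a remainder we use any geodesic between the appropriate orbit points. This defines a boundary map, and we apply Theorem \ref{bands} to it. Each vertex of the triangulation carries the label of its side.

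Give an edge $e$ the \emph{weight}
$$
q(e)=\max\{\lfloor\ell(e)/\lambda s\rfloor-1,\,0\}
$$
if its ends have different labels, neither of them in $U$. Give all other edges weight zero. By Lemma \ref{opposite}, an edge of positive weight gives opposite typical runs of $q(e)$ cells in the blocks at its ends. Distinct ends at one vertex give disjoint runs. A weight of $A$ or more would give a comb with one tooth that avoids $U$. Therefore
\begin{equation}\label{cap}
q(e)\le A-1\quad\text{for every edge }e.
\end{equation}

\begin{proposition}\label{cover}
We have $2\sum_eq(e)\ge KNL\,(1-C/M)-CE$.
\end{proposition}

\begin{proof}
The sides with labels outside $U$ have total length at least $KN(1-4/M)(L-1)\lambda s$. The sides with labels in $U$ have total length at most $4KNLs/M$, and this also bounds the sum of $\ell(e)$ over the edges that meet them. By Theorem \ref{bands}(2), the other edges satisfy
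$$
\frac2{\lambda s}\sum\ell(e)\ge KNL\,(1-C/M)-CE .
$$
Passing from $\ell(e)/\lambda s$ to whole cells loses at most $2$ for each edge.

It remains to consider an edge with the same label $\beta\notin U$ at both ends. Lemma \ref{opposite} gives runs $I,I'$ of $q$ cells in $\beta$, paired by a reflection. The cells of $I$ on one side of the centre of the reflection form a run of at least $(q-1)/2$ cells that is disjoint from its partner. Since $\beta$ is not a comb with no teeth, $q\le2C_2+1$. So these edges also lose a bounded amount each.
\end{proof}

Fix a vertex $v$ in the universal cover of the triangulation. Let $e_1,\dots,e_r$ be the edges at $v$ in order, let $v_i$ be the other end of $e_i$, and let $f_i$ be the edge from $v_i$ to $v_{i+1}$. The edges $f_{i-1},e_i,f_i$ project to distinct ends at the image of $v_i$, so they give disjoint runs in its block.

\begin{proposition}\label{fan}
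We have $\sum_{i=1}^rq(e_i)+\sum_{i=1}^{r-1}q(f_i)\le Ar$.
\end{proposition}

\begin{proof}
For $a\le c$ put
$$
W(a,c)=\sum_{i=a}^cq(e_i)+\sum_{i=a}^{c-1}q(f_i)-A(c-a+1).
$$
Suppose that the proposition fails, and let $[a,c]$ be a shortest interval with $W(a,c)>0$. By (\ref{cap}) we have $c>a$, and $\sum_{i=a}^cq(e_i)\ge c-a+1$. The runs of the $e_i$ are disjoint in the block of $v$, so $c-a+1\le L$.

For $a<j\le c$ we have
$$
W(a,c)=W(a,j-1)+q(f_{j-1})+W(j,c).
$$
By minimality the first and last terms on the right are at most zero. Hence
\begin{equation}\label{prefix}
q(f_{j-1})>0\qquad\text{and}\qquad W(a,j-1)+q(f_{j-1})>0 .
\end{equation}
Taking $j=a+1$ and using (\ref{cap}), we also find $q(e_a)>0$. So none of $v,v_a,\dots,v_c$ has its label in $U$, and consecutive terms of this sequence have different labels.

Suppose that all these labels are distinct. In the block of $v_i$ take the run of $e_i$ and, if $i>a$, the run of $f_{i-1}$. Since $W(a,c)>0$, we obtain a comb.

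Otherwise let $v_j$ be the first vertex whose label has already occurred. Then $j>a$, and $v_j$ has the same label as one of $v,v_a,\dots,v_{j-2}$. Use the blocks of $v,v_a,\dots,v_{j-1}$ with the same runs as before, and add the run of $f_{j-1}$ in the block of $v_{j-1}$. This last run is opposite to a run in an earlier block. By (\ref{prefix}) we again obtain a comb.

In both cases the comb avoids $U$, which contradicts Lemma \ref{exceptional}(3).
\end{proof}

\subsection{Proof of Theorem \ref{lower}}
Sum Proposition \ref{fan} over the $V$ vertices of the triangulation of $S$. Every edge occurs twice among the $e_i$. An interior edge occurs twice among the $f_i$, and a boundary edge occurs once. Using (\ref{cap}) for the $V$ boundary edges, we get
$$
4\sum_eq(e)\le2AE+AV .
$$
Combining this with Proposition \ref{cover} and (\ref{edges}) gives
$$
KNL\,(1-C/M)\le(M+C)(6\gamma+3V).
$$
Here $V\le2KN$ and $L=M^2$, so the term containing $V$ can be absorbed on the left. With a larger $C$,
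$$
\frac\gamma K\ge\Big(1-\frac CM\Big)\frac{NL}{6M}.
$$
Since $\log(dn)=(1+o(1))\log n$, we have
$$
\frac{NL}M=(1+o(1))\frac n{sM}=(1+o(1))\frac{hn}{\log n}.
$$
Choosing $M$ large in terms of $\epsilon$ completes the proof. \qed

\subsection{Proofs of Theorems \ref{main} and \ref{mcg}}\label{final}
By symmetry, $(g_1^{\pm1},\dots,g_d^{\pm1})$ has the same law for every choice of signs. Apply Theorem \ref{lower} to each choice, and apply Theorem \ref{upper} with $h'=(1+\epsilon)h$ to each $g_i$. Before conditioning, the total probability of failure is at most
$$
2^d\exp(-n^{1/2})+d\exp(-n^{1/3}).
$$

Let $\nu$ be the image of $\mu^{*k}$ in $G/[G,G]$. It is symmetric, and its support has polynomial size in $k$. Therefore
$$
\Prob\big(w_{2k}\in[G,G]\big)=\sum_x\nu(x)^2\ge\frac1{|\supp\nu|}\ge k^{-C}\qquad(k\ge2).
$$
So conditioning multiplies the probability of failure by at most $n^{Cd}=\exp(n^{o(1)})$. The result is still less than $\exp(-n^{1/4})$.

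Suppose that no failure occurs. The upper bound in Theorem \ref{main} follows from the triangle inequality. For the lower bound, by homogeneity, continuity and the freedom to choose signs, we may assume that the $t_i$ are non-negative integers, not all zero. Put
$$
w=g_1^{jt_1}\cdots g_d^{jt_d}.
$$
Applying Theorem \ref{lower} to those powers of $w$ that lie in $[G,G]$, we get
$$
\scl(w)\ge(1-\epsilon)\,j\,\frac{hn}{6\log n}\sum_it_i .
$$
By (\ref{bavard}) we have $\scl(w)\le j\scl(\sum t_ig_i)+d/2$. Dividing by $j$ and letting $j\to\infty$ proves Theorem \ref{main}.

The groups in Theorem \ref{mcg} have finite abelianization. The mapping class group acts acylindrically on the hyperbolic curve graph, and pseudo-Anosov elements are loxodromic \cite{MM,Bow}. A fully irreducible element is loxodromic and weakly properly discontinuous on the free factor complex \cite{BF}. It is therefore loxodromic for some acylindrical action of $\operatorname{Out}(F_r)$ on a countable hyperbolic graph \cite[Theorem 1.4]{Osin}.

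In both cases, a subgroup that contains a loxodromic element and is not virtually cyclic is non-elementary \cite[Theorem 1.1]{Osin}. Theorem \ref{mcg} now follows from Theorem \ref{main} with $d=1$ and the Borel--Cantelli lemma. \qed

\begin{remark}
Let $d=\lceil n^a\rceil$ with $0<a<1/4$. The product $g_1\cdots g_d$ is a walk of $dn$ steps. Theorem \ref{upper} applies to it, and its error probability survives the conditioning. So with probability tending to $1$,
$$
\scl(g_1+\dots+g_d)\le\frac{1+o(1)}{1+a}\,d\,\frac{hn}{6\log n}.
$$
Thus the conclusion of Theorem \ref{main} fails for this $d$, and hence for every larger $d$.
\end{remark}

\begin{remark}
Let $G$ be a mapping class group and $\mu$ a measure as in Theorem \ref{mcg}. The walk with law $\mu\otimes\mu$ on $G\times G$ has entropy $2h$, and it acts non-elementarily on the curve graph through the first factor. A homogeneous quasimorphism on $G\times G$ is a sum of one from each factor, and the defects add. By (\ref{bavard}), the $\scl$ of a pair is the larger of the $\scl$ of its two coordinates. So the limit for this walk is $h/6$ rather than $2h/6$, and acylindricity cannot be omitted.
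\end{remark}

\end{document}
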